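\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}
\title{Dark solitons in the large time asymptotics of the one-dimensional Schr\"odinger equation with a subcritical defocusing nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider spatially localized solutions of the Schr\"odinger equation on the line with the defocusing nonlinearity $|u|^\alpha u$. For every $0<\alpha<2$ we construct solutions that decay like $t^{-1/2}$ and carry any prescribed number of dark solitons for all large times. The background on which the solitons travel is the dispersing solution itself. As a consequence, modified scattering in the uniform norm, which holds for all weighted data when $\alpha=2$, fails at every subcubic power. The failure occurs for data with any given finite amount of smoothness and decay. The proof combines matched expansions on three scales with a polynomial bound for the linearized flow.
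\end{abstract}

\section{Introduction}
\textbf{Background and historical notes.} This paper concerns the behavior as $t\to\infty$ of localized solutions to
\begin{equation}\label{NLS}
i\partial_tu+\tfrac12\partial_x^2u+\lambda|u|^\alpha u=0,\qquad x\in\R .
\end{equation}
For $\alpha\le2$ the nonlinearity is of long range, and a free wave is no longer a good approximation. For real $\lambda$, one expects a dispersing solution to satisfy
\begin{equation}\label{MS}
u(t,x)=t^{-1/2}e^{iS(t,x)}W(x/t)+o_{L^\infty_x}(t^{-1/2})
\end{equation}
with a fixed profile $W$ and a real phase $S$. We refer to (\ref{MS}) as uniform modified scattering. At the critical power $\alpha=2$, the phase correction appears in the wave operators of Ozawa \cite{Oz}, and Hayashi and Naumkin \cite{HN} proved (\ref{MS}) for small data. In the defocusing case $\lambda<0$, Deift and Zhou \cite{DZ} proved it for \emph{all} data with $u_0,\partial_xu_0,xu_0\in L^2$.

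In the subcritical range $\alpha<2$, large data are well understood if the nonlinearity is strongly dissipative. Following Kita and Shimomura \cite{KS}, Liu and Zhang \cite{LZ} assumed $\im\lambda>\alpha|\re\lambda|/(2\sqrt{\alpha+1})$. For weighted data of any size they obtained the decay rate $t^{-1/\alpha}$ when $\alpha>4/3$. When $\alpha>(7+\sqrt{145})/12$ they also obtained a uniform asymptotic formula, with a complex phase. They single out the subcritical problem with real $\lambda$ as open.

The following is known about that problem. Hayashi, Kaikina and Naumkin \cite{HKN} obtained (\ref{MS}) for small analytic data without zeros. Shen and Wu \cite{SW} constructed modified wave operators for final states of a similar kind, for all $0<\alpha<2$. In the defocusing case the rescaled density converges weakly for large data \cite{CCH}. Also in that case, Kawamoto and Mizutani \cite{KM} constructed solutions satisfying (\ref{MS}) with large Sobolev profiles $W$, for $4/\sqrt7<\alpha<2$. Most recently, Miyazaki \cite{Mi} treated the defocusing Cauchy problem for $8/5<\alpha<2$ and small $\|\langle x\rangle^2u_0\|_{L^2}$. He proved modified scattering in $L^2$ and the bounds
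\begin{equation}\label{small}
\|u(t)\|_{L^\infty}\lesssim t^{-1/2},\qquad \|\mathcal Lu(t)\|_{L^2}\lesssim t^{1-\alpha/2},\qquad \mathcal L=x+it\partial_x .
\end{equation}

Every one of these results describes the solution by a single profile on the scale $x\sim t$. Moreover, the defocusing equation has no solitary waves of finite mass. It is therefore natural to ask whether (\ref{MS}) holds for all large defocusing solutions, at least for $\alpha$ near $2$. We show that the answer is negative for every $0<\alpha<2$. The asymptotics of a localized solution can contain dark solitons.

\medskip
\noindent\textbf{Notation and function spaces.} From now on $\lambda=-1$ and $\sigma=\alpha/2\in(0,1)$. For an integer $k\ge0$ we let $X^k=H^k\cap L^2(\langle x\rangle^{2k}dx)$. Its norm $\|\cdot\|_k$ is equivalent to $\sum_{i+l\le k}\|x^i\partial^l\cdot\|_{L^2}$. We fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

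Let $m>0$, and let $c_s=(\sigma m^\sigma)^{1/2}$ be the speed of sound at density $m$. For $0<|c|<c_s$, equation (\ref{NLS}) has the dark soliton $\sqrt m\,e^{-im^\sigma t}\phi_{m,c}(x-ct)$, where
\[
\phi_{m,c}(z)=\Big(\frac{R(z)}m\Big)^{1/2}\exp\Big(i\int_{-\infty}^zY\Big),\qquad Y=c\Big(1-\frac mR\Big).
\]
Here $R$ is even, $0<R<m$, and $R\to m$ exponentially at infinity; see Section \ref{S2}. The momentum of the soliton is $P(c)=\int(R-m)Y\,dz$. We call $(m,c)$ \emph{admissible} if $P'(c)<0$. This is the usual stability condition \cite{Lin,Ch}. By Lemma \ref{adm}, all speeds are admissible if $1\le\alpha<2$, and speeds near $\pm c_s$ are admissible for every $\alpha\in(0,2)$.

\medskip
\noindent\textbf{Main results.} The first theorem constructs the solutions.

\begin{thm}\label{T1}
Let $0<\alpha<2$, $\delta>0$ and $y_1<\dots<y_N$, and let $n\ge\max\{2,1/\alpha\}$ be an integer. Let $\rho_*$ be a smooth positive function, equal to $|y|^{-2n}$ for large $|y|$ and to a constant $m_j$ near each $y_j$. Let $(m_j,c_j)$ be admissible.

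Then there are $t_0,\kappa>0$ and a nowhere vanishing solution $u\in C([t_0,\infty);X^{n-1})$ of (\ref{NLS}) such that
\begin{equation}\label{main}
u(t,x)=\frac{e^{i\frac{x^2}{2t}+i\Theta(t,x)}}{\sqrt t}\sqrt{\rho_\infty\Big(\frac xt\Big)}\,\prod_{j=1}^N\phi_{m_j,c_j}\Big(\frac{x-x_j(t)}{t^{\alpha/4}}\Big)+O_{L^\infty_x}(t^{-\frac12-\kappa}),
\end{equation}
with the following properties.

(a) The function $\rho_\infty$ is continuous and positive, $\rho_\infty(y_j)=m_j$, and $|\rho_\infty-\rho_*|\le\delta$. It coincides with $\rho_*$ outside the $\delta$-neighbourhoods of the points $y_j$.

(b) The phase $\Theta$ is real, $|\partial_x\Theta|\le Ct^{-\alpha/4-\kappa}$, and
\[
x_j(t)=y_jt-\frac{4c_j}\alpha\,t^{1-\alpha/4}\big(1+O(t^{-\kappa})\big).
\]

(c) If $\alpha>1$, there is a function $W$ with $|W|^2=\rho_\infty$ such that
\[
u(t,x)=\frac1{\sqrt t}\,W\Big(\frac xt\Big)\exp\Big(i\frac{x^2}{2t}-i\frac{t^{1-\alpha/2}}{1-\alpha/2}\Big|W\Big(\frac xt\Big)\Big|^\alpha\Big)+o_{L^2_x}(1).
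\]
\end{thm}

\begin{rem}
The mass displaced by the solitons tends to zero, which is why they do not appear in (c). Their relative depth does not tend to zero, so in the uniform norm they belong to the leading term. For $1\le\alpha<2$, the limit of $t|u(t,x_j(t))|^2$ can be any number in $(0,m_j)$.
\end{rem}

The second theorem answers the question raised above.

\begin{thm}\label{T2}
Let $0<\alpha<2$ and $k\ge1$. There is a nowhere vanishing $u_0\in X^k$ such that the solution of (\ref{NLS}) with $u(0)=u_0$ satisfies $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$ and has the following properties.

(a) The functions $y\mapsto\sqrt t\,|u(t,ty)|$ have no limit in $L^\infty$ as $t\to\infty$. Hence (\ref{MS}) is false for every profile $W$ and every real phase $S$.

(b) For large $t$, $\|\mathcal Lu(t)\|_{L^2}\gtrsim t^{1/2-\alpha/8}$.

\noindent If $\alpha<4/(2k+1)$, then $\|u_0\|_k$ can be taken arbitrarily small.
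\end{thm}

\begin{rem}
By \cite{DZ}, statement (a) is impossible at $\alpha=2$. For $\alpha>4/3$ the exponent in (b) exceeds $1-\alpha/2$. Thus the second bound in (\ref{small}) does not extend to large data for any power covered by \cite{Mi}.
\end{rem}

\begin{rem}
We do not prove that (\ref{main}) is stable under perturbations of the data. Nor do we prove that every large solution decays like $t^{-1/2}$ or has an expansion of this form. The theorems show that any uniform description of all large solutions must include dark solitons.
\end{rem}

\medskip
\noindent\textbf{Strategy of the proof.} A dispersing solution has density of order $1/t$. A dark soliton on such a background has width $t^{\alpha/4}$ and responds to changes in a time $t^{\alpha/2}$. The background itself changes in a time $t$. Exactly when $\alpha<2$, then, the soliton can follow the expansion adiabatically. Its momentum is an adiabatic invariant, and this keeps its relative depth constant.

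As the soliton widens it exchanges mass with the background. This forces an acoustic field on the intermediate scale $t^{1-\alpha/4}$. Its equation is singular at two sonic points, and we need the solution that is smooth at both. This requirement determines the correction $\rho_\infty-\rho_*$ near the points $y_j$. Matching the scales $t^{\alpha/4}$, $t^{1-\alpha/4}$ and $t$, we obtain an approximate solution with error $O(t^{-\infty})$.

A direct use of Gronwall's inequality loses a factor $\exp(Ct^{1-\alpha/2})$, which even this error cannot absorb. The second step is to prove that the linearized flow grows only polynomially. The exact solution is then obtained by solving backward from infinity.

Several ideas come from earlier work. Dark solitons on slowly varying backgrounds, and the shelves that they emit, were described formally in \cite{KY,BA,ANHF}; see \cite{HM} for a rigorous effective dynamics in an external field. Expansions with an inner, a self-similar and a remote region are familiar from blowup constructions such as \cite{KST}. Our remote expansion is of the amplitude-phase type used in \cite{SW}. The backward compactness argument is that of Merle \cite{Me} and Martel and Merle \cite{MM}; multi-solitons on a constant background are constructed in \cite{Au}. The coercivity near a soliton is that of \cite{GSS,Lin}. Away from the solitons, our energy is a variant of the linearized energy of \cite{KM}. Finally, as in \cite{HKN,CN}, polynomial tails keep the solution away from the singularity of the nonlinearity at $u=0$.

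\medskip
\noindent\textbf{Outline.} Section \ref{S2} collects facts on dark solitons. The approximate solution is built in Section \ref{S3}, and the linearized flow is estimated in Section \ref{S4}. Both theorems are proved in Section \ref{S5}.

\section{Dark solitons}\label{S2}
For a pair $\Sigma=(\rho,U)$ of functions of one variable with $\rho>0$, and for $h>0$, we set
\[
\cF_h(\Sigma)=\Big(\rho U,\ \tfrac12U^2+\rho^\sigma-h^2Q(\rho)\Big),\qquad Q(\rho)=\frac{(\sqrt\rho)''}{2\sqrt\rho}.
\]
Let $J(a,w)=(w,a)$. The linearization of $\cF_h$, composed with $J$, is the symmetric operator
\begin{equation}\label{lin}
J\cF_h'(\Sigma)(a,w)=\Big(Uw+\sigma\rho^{\sigma-1}a-\frac{h^2}{4\rho}\big(\rho(a/\rho)'\big)',\ \rho w+Ua\Big).
\end{equation}
With $\e=(m,0)$, the travelling wave equation for $S_0=(R,Y)$ is
\begin{equation}\label{TW}
\cF_1(S_0)-cS_0=\cF_1(\e)-c\,\e .
\end{equation}
The scaling $R_{m,c}(z)=mR_{1,cm^{-\sigma/2}}(m^{\sigma/2}z)$ reduces it to the case $m=1$. In that case $Y=c(1-1/R)$, and one integration gives
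\[
(R')^2=4(1-R)^2\big(R\,\Omega(R)-c^2\big),\qquad \Omega(R)=2\sigma\int_0^1(1-s)(1-s+sR)^{\sigma-1}ds .
\]
On $(0,1]$ the function $R\,\Omega(R)$ has a positive derivative and increases from $0$ to $\sigma$. This gives the soliton for $0<c^2<\sigma$. Its minimum is determined by $R\,\Omega(R)=c^2$.

\begin{lem}\label{adm}
There is $c_*\in[0,c_s)$ such that $(m,c)$ is admissible for $c_*<|c|<c_s$. If $1\le\alpha<2$, one can take $c_*=0$.
\end{lem}
\begin{proof}
We may assume $m=1$ and $c>0$. The substitution $R\,\Omega(R)=c^2/\cos^2\vartheta$ gives
\[
P(c)=\int_0^{\arccos(c/c_s)}g(R)\,d\vartheta,\qquad g(R)=2\Big[1+\frac{R}{1-R}\Big(1+\frac{\Omega'}{\Omega}(R)\Big)\Big]^{-1}.
\]
Here $g(1)=0$, and $R$ increases with $c$ for fixed $\vartheta$. The function $\Omega$ is an average of strictly log-convex functions. Hence $\Omega'/\Omega$ increases strictly, from $1-1/\sigma$ at $R=0$ to $(\sigma-1)/3$ at $R=1$. Thus $g'<0$ wherever $\Omega'/\Omega>-1$. This holds near $R=1$, and on all of $(0,1)$ if $\sigma\ge1/2$.
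\end{proof}

Let $\cH_0=J(\cF_1'(S_0)-c)$ and $\cH_\infty=J(\cF_1'(\e)-c)$. Since $c^2\ne c_s^2$, the operator $\cH_\infty$ is an invertible matrix plus a matrix multiple of $\partial_z^2$. It is therefore a bijection on pairs of polynomials.

Let $\mathcal P$ be the algebra of smooth functions $f$ for which there are polynomials $f^\pm$ such that $f-f^\pm$ decreases rapidly, with all its derivatives, at $\pm\infty$. The maps $f\mapsto f^\pm$ respect products and derivatives.

\begin{lem}\label{spec}
(a) If $g\in\mathcal P^2$ and $\langle g,S_0'\rangle=0$, then $\cH_0r=g$ has a solution $r\in\mathcal P^2$.

(b) Let $(m,c)$ be admissible, and let $\psi\in C_0^\infty(\R)^2$ satisfy $\langle\psi,S_0'\rangle=1$. Then
\[
\|r\|_{H^1\times L^2}^2\le C\langle\cH_0r,r\rangle+C'\langle J(S_0-\e),r\rangle^2+C'\langle\psi,r\rangle^2 .
\]
\end{lem}
\begin{proof}
For $r=(a,w)$ we have
\[
\langle\cH_0r,r\rangle=\langle La,a\rangle+\int R\Big(w+\frac{Y-c}Ra\Big)^2dz,
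\]
where
\[
La=-\frac{(R(a/R)')'}{4R}+\frac{\sigma R^\sigma-(Y-c)^2}R\,a .
\]
This is a Sturm--Liouville operator whose coefficients converge exponentially. Its essential spectrum starts at $(c_s^2-c^2)/m>0$. Differentiating (\ref{TW}) gives
\begin{equation}\label{ker}
\cH_0S_0'=0,\qquad \cH_0\partial_cS_0=J(S_0-\e).
\end{equation}
In particular $LR'=0$. Since $R'$ has exactly one zero, $L$ has exactly one negative eigenvalue, and its kernel is $\R R'$.

For (a), we first subtract from $r$ an element of $\mathcal P^2$ with polynomial parts $\cH_\infty^{-1}g^\pm$. The new right side is a Schwartz function orthogonal to $S_0'$. Eliminating $w$ leaves an equation for $a$ whose right side is a Schwartz function orthogonal to $R'$. It has a solution in $H^2$. This solution is a Schwartz function, as one sees by inverting the limit of $L$ at infinity.

For (b), the form of $\cH_0$ is the sum of a coercive form and a compact one. It has index one and kernel $\R S_0'$. By (\ref{ker}) it takes the value $P'(c)<0$ at $\partial_cS_0$. On the hyperplane $\langle J(S_0-\e),r\rangle=0$ it is therefore nonnegative, and it vanishes there only on $\R S_0'$. Hence it is coercive if in addition $\langle\psi,r\rangle=0$. This implies (b).
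\end{proof}

\section{Construction of an approximate solution}\label{S3}
\subsection{Hydrodynamic reduction of the problem}
Write $u(t,x)=t^{-1/2}e^{ix^2/2t}v(t,x/t)$ and $y=x/t$, and set
\[
\tau=\log t,\quad D=t\partial_t,\quad b=1-\tfrac\sigma2,\quad \ep=t^{\sigma-1},\quad \eta=t^{-\sigma/2},\quad h=\ep\eta=t^{-b}.
\]
Then (\ref{NLS}) becomes
\begin{equation}\label{veq}
i\ep Dv+\tfrac12h^2v_{yy}-|v|^\alpha v=0 .
\end{equation}
For $v=\sqrt\rho\,e^{i\theta}$ and $U=h\theta_y$, the left side of (\ref{veq}) is equal to $Ev$, where
\begin{equation}\label{E}
E=\frac{i\ep}{2\rho}\big(D\rho+\eta(\rho U)_y\big)-\mathcal B,\qquad \mathcal B=\ep D\theta+\tfrac12U^2+\rho^\sigma-h^2Q(\rho).
\end{equation}
The equations $\im E=0$ and $\eta\mathcal B_y=0$ form the following system for $\Sigma=(\rho,U)$:
\begin{equation}\label{EK}
(D+B)\Sigma+\eta\,\partial_y\cF_h(\Sigma)=0,\qquad B=\operatorname{diag}(0,b).
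\end{equation}
We call a function of $(t,y)$ \emph{negligible} if it is $O(t^{-M}\langle y\rangle^{-M})$ for every $M$, together with all its derivatives. Let $S_0^j=(R_j,Y_j)$ be the soliton with parameters $(m_j,c_j)$, and let $\e_j=(m_j,0)$.

\begin{prop}\label{app}
Under the assumptions of Theorem \ref{T1}, there are smooth functions $V=\sqrt\rho\,e^{i\theta}$, $\xi_j(t)$ and $\gamma_j(t)$, defined for large $t$, with
\begin{equation}\label{xi}
\xi_j\to y_j,\qquad D\xi_j=\eta\gamma_j,\qquad |\gamma_j-c_j|+|D\gamma_j|\le C\ep^{3/4},
\end{equation}
and with the properties below. Here $U=h\theta_y$, $\Sigma=(\rho,U)$, $z_j=(y-\xi_j)/h$ and $\zeta_j=\ep z_j$.

(a) The error $E$ in (\ref{E}) is negligible.

(b) For $|\zeta_j|\le2$, in the variables $\tau$ and $z=z_j$,
\[
|\partial_\tau^i\partial_z^l(\Sigma-S_0^j)|\le C_{il}\,\ep^{3/4}\langle z\rangle^{-l}.
\]

(c) We have $\rho\asymp\langle y\rangle^{-2n}$, and $|\eta U_y|\le C$ where $|\zeta_j|\ge1$ for all $j$. Each derivative of positive order of $\log\rho$ and of $\theta$ is bounded by a power of $t$, uniformly in $y$.

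(d) For some $\kappa>0$ and some $\rho_\infty$ as in Theorem \ref{T1}(a), uniformly in $y$,
\[
\rho=\rho_\infty(y)\prod_j\frac{R_j(z_j)}{m_j}+O(t^{-\kappa}),\qquad U=\sum_jY_j(z_j)+O(t^{-\kappa}).
\]

(e) If $\alpha>1$, then $\theta+(1-\sigma)^{-1}t^{1-\sigma}\rho_\infty^\sigma$ has a limit for each $y\notin\{y_1,\dots,y_N\}$.
\end{prop}

\subsection{The formal expansions near a soliton}
We consider one soliton and drop the index $j$. In the variables $(\tau,\zeta)$ and $(\tau,z)$, the system (\ref{EK}) takes the forms
\begin{align}
(\partial_\tau+\tfrac\sigma2\zeta\partial_\zeta+B)\Sigma+\partial_\zeta\big(\cF_\ep(\Sigma)-\gamma\Sigma\big)&=0,\label{out}\\
\mathcal R:=\ep(\partial_\tau+bz\partial_z+B)\Sigma+\partial_z\big(\cF_1(\Sigma)-\gamma\Sigma\big)&=0.\label{inn}
\end{align}
We solve both by formal power series in $\ep$. \emph{In this subsection all coefficients are polynomials in $\tau$}, and $\partial_\tau\ep=-(1-\sigma)\ep$. Observe that $\partial_\tau+\mu$ maps the polynomials in $\tau$ onto themselves for every $\mu\in\R$.

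The matrix $M_0=\left(\begin{smallmatrix}0&m\\ \sigma m^{\sigma-1}&0\end{smallmatrix}\right)$ has eigenvalues $\pm c_s$. We start with the acoustic problem.

\begin{lem}\label{ac}
Let $\mu\in\R$, $\beta\in\R^2$, and let $f^\pm$ be smooth on $\pm\zeta\ge0$. There are $A^\pm$, smooth on $\pm\zeta\ge0$, such that
\begin{equation}\label{aceq}
(\partial_\tau+\mu+B)A^\pm+(\tfrac\sigma2\zeta-c+M_0)\partial_\zeta A^\pm=f^\pm,\qquad A^+(0)-A^-(0)=\beta .
\end{equation}
\end{lem}
\begin{proof}
This is a linear system of ordinary differential equations for the coefficients of the powers of $\tau$. It is singular only at the sonic points $\zeta_\pm=2(c\pm c_s)/\sigma\ne0$. We solve it near $0$ on either side with the required jump, cut off the result, and subtract. It remains to find a solution in $C^\infty(\R)$ for a right side $f\in C^\infty(\R)$.

In an eigenbasis of $M_0$, the operator $\mu+(\frac\sigma2\zeta-c+M_0)\partial_\zeta$ has the diagonal entries $\mu+\frac\sigma2(\zeta-\zeta_\pm)\partial_\zeta$. For $\mu>0$ they are inverted by
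\[
f\mapsto\int_0^\infty e^{-\mu s}f\big(\zeta_\pm+e^{-\sigma s/2}(\zeta-\zeta_\pm)\big)\,ds .
\]
This map has norm at most $1/\mu$ on $C^l(I)$, for every $l$ and every compact interval $I$ containing $\zeta_\pm$. For large $\mu$, a Neumann series therefore takes care of $\partial_\tau+B$ and gives a smooth solution.

Differentiation in $\zeta$ replaces $\mu$ by $\mu+\sigma/2$. Conversely, a primitive of a solution of the differentiated equation solves the original equation up to an error independent of $\zeta$. That error is removed by adding a polynomial in $\tau$. Thus the general case follows from the case of large $\mu$.
\end{proof}

\begin{lem}\label{formal}
There are formal series
\[
\gamma=c+\sum_{k\ge1}\ep^kc^{(k)},\qquad \Sigma^{\rm in}=\sum_{k\ge0}\ep^kS_k(z),\qquad \Sigma^\pm=\sum_{k\ge0}\ep^kA_k^\pm(\zeta),
\]
with $S_k\in\mathcal P^2$, $A_0^\pm=\e$ and $A_k^\pm$ smooth on $\pm\zeta\ge0$, such that $\Sigma^{\rm in}$ solves (\ref{inn}), $\Sigma^\pm$ solve (\ref{out}), and
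\begin{equation}\label{match}
S_k^\pm(z)=\sum_{i=0}^k\partial_\zeta^iA^\pm_{k-i}(0)\,\frac{z^i}{i!}.
\end{equation}
\end{lem}
\begin{proof}
The solvability conditions will come from the momentum balance. For $f\in\mathcal P$ put
\[
[f]=f^+(0)-f^-(0),\qquad {\rm fp}\!\int f=\int_0^\infty(f-f^+)+\int_{-\infty}^0(f-f^-),
\]
so that ${\rm fp}\!\int f'=[f]$. With $p=(\rho-m)U$, a computation gives
\[
J(\Sigma-\e)\cdot\mathcal R=\ep\big(\partial_\tau p+b(zp)_z\big)+(\Psi-\gamma p)_z,
\]
where
\[
\Psi=\Big(\rho-\frac m2\Big)U^2+\frac{\sigma\rho^{1+\sigma}}{1+\sigma}-m\rho^\sigma-(\rho-m)Q(\rho)+\frac{\rho_z^2}{8\rho}.
\]
For any series $\Sigma=S_0+\ep S_1+\cdots$ with coefficients in $\mathcal P^2$ we thus have
\begin{equation}\label{mom}
I:={\rm fp}\!\int J(\Sigma-\e)\cdot\mathcal R=\ep\,\partial_\tau\,{\rm fp}\!\int p+[\Psi-\gamma p].
\end{equation}
A subscript $k$ will denote the coefficient of $\ep^k$. We have $\mathcal R_0=0$ and
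\begin{equation}\label{Rk}
\mathcal R_k=\partial_zJ\cH_0S_k-c^{(k)}S_0'-f_k,
\end{equation}
where $f_k\in\mathcal P^2$ depends only on the terms of index less than $k$. If $\mathcal R_i=0$ for $i<k$, then (\ref{ker}) gives
\[
I_k=\langle J(S_0-\e),\mathcal R_k\rangle=\langle g_k,S_0'\rangle,\qquad g_k=J\int_0^zf_k .
\]
In particular, $I_k$ then depends only on the terms of index less than $k$.

Our induction hypothesis is that the terms of index less than $k$ have been chosen so that (\ref{out}), (\ref{inn}) and (\ref{match}) hold at these orders, and so that $I_k=0$. It holds for $k=1$: by (\ref{mom}), applied with $\Sigma=S_0$, we have $I_1=\partial_\tau P(c)=0$.

Since $I_k=0$, Lemma \ref{spec}(a) gives $\widehat S\in\mathcal P^2$ with $\cH_0\widehat S=g_k$. For $\beta\in\R^2$ it also gives $S_\beta$, linear in $\beta$, with $\cH_0S_\beta=\cH_\infty\beta$. Both polynomial parts of $S_\beta$ are equal to $\beta$. By (\ref{ker}),
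\[
S_k=\widehat S+S_\beta+c^{(k)}\partial_cS_0
\]
solves $\mathcal R_k=0$ for every choice of $\beta$ and $c^{(k)}$. Its polynomial parts do not depend on $c^{(k)}$.

At order $k$, equation (\ref{out}) has the form (\ref{aceq}) with $\mu=-k(1-\sigma)$. Its right side involves only terms of index less than $k$, because $A_0^\pm$ is constant. We solve it by Lemma \ref{ac}, with the jump $[\widehat S]$. We then choose $\beta$ so that $S_k^\pm(0)=A_k^\pm(0)$.

To check (\ref{match}), consider two series: the polynomial part of $\Sigma^{\rm in}$ at $\pm\infty$, and the series obtained from $\Sigma^\pm$ by setting $\zeta=\ep z$ and expanding. Both solve (\ref{inn}) up to order $k$, and they agree below order $k$. The difference of their $k$th coefficients is therefore a polynomial annihilated by $\cH_\infty\partial_z$. So it is constant in $z$, and it vanishes at $z=0$.

It remains to choose $c^{(k)}$. The polynomial parts of $p$ are $O(\ep^2)$, so $[\Psi-\gamma p]_{k+1}$ does not depend on $c^{(k)}$. Hence (\ref{mom}) gives
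\[
I_{k+1}=P'(c)\big(\partial_\tau-k(1-\sigma)\big)c^{(k)}+\text{terms already determined}.
\]
Since $P'(c)\ne0$, we can arrange that $I_{k+1}=0$. This completes the induction.
\end{proof}

Next we bound the acoustic terms for large $\zeta$. Let
\[
y'=\eta\zeta=y-\xi,\qquad d=(\eta^2+y'^2)^{1/2},
\]
and let $D'$ be $t\partial_t$ at fixed $y'$. On either of the regions $t\ge1$, $0\le\pm y'\le1$, we write $f=\cO(\mathsf w)$ if $|D'^i(d\,\partial_{y'})^lf|\le C_{il}\mathsf w$ for all $i,l$. Note that $\ep=\eta^{2(1-\sigma)/\sigma}$. Fix $\nu$ with $0<\nu<\min\{1,2(1-\sigma)/\sigma\}$.

\begin{lem}\label{size}
For $k\ge1$, the pair $(\rho_k,U_k)=\ep^kA_k^\pm$ satisfies
\begin{equation}\label{sz}
\rho_k=\cO(d^{k\nu}),\qquad D'\rho_k=\cO(\eta d^{k\nu-1}),\qquad U_k=\cO(\eta d^{k\nu-1}).
\end{equation}
\end{lem}
\begin{proof}
We argue by induction on $k$. The equation (\ref{aceq}) has a regular singular point at infinity. Hence $A_k^\pm$ and all its derivatives $(\zeta\partial_\zeta)^lA_k^\pm$ grow at most like one fixed power of $|\zeta|$. Thus, for some half-integer $q>0$,
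\begin{equation}\label{crude}
(\rho_k,U_k)=\cO\big((d/\eta)^qd^{k\nu}\big).
\end{equation}
This gives (\ref{sz}) for $|y'|\le\eta$. By the induction hypothesis, the equation at order $k$ reads
\[
(D'+B)(\rho_k,U_k)=-\eta\,\partial_{y'}\big((M_0-c)(\rho_k,U_k)+\cO(d^{k\nu})\big).
\]
If (\ref{crude}) holds with some $q\ge0$, the right side is $\cO((d/\eta)^{q-1}d^{k\nu})$. For $|y'|\ge\eta$, we apply $(y'\partial_{y'})^l$ and integrate at fixed $y'$, starting from the time at which $\eta=|y'|$. The time derivatives are then read off from the equation. This improves $q$ to $\max\{q-1,0\}$, so that we eventually reach $q=0$. The right side is now $\cO(\eta d^{k\nu-1})$, which bounds $D'\rho_k$. Since $b>\sigma/2$, one more integration bounds $U_k$.
\end{proof}

\subsection{Proof of Proposition \ref{app}}
We sum the series by Borel's procedure. Suppose that the bounds on terms $f_k$ and on their derivatives improve, at each step, by a fixed positive power of a small quantity $\varpi$. If $L_k\to\infty$ fast enough, then $\sum\chi(L_k\varpi)f_k$ differs from each partial sum by a function that obeys the bounds of the first omitted term.

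\medskip
\noindent\textbf{Step 1: near one soliton.} We sum the series for $\gamma$ with $\varpi=\ep$, and set $\xi=y_j-\int_t^\infty\eta\gamma\,ds/s$. This gives (\ref{xi}).

By (\ref{match}), the polynomials $S_k^\pm$ have degree at most $k-1$ for $k\ge1$. On $|z|\le2\ep^{-1/2}$, the term $\ep^kS_k$ is therefore $O(\ep^{k/2})$. We sum $\Sigma^{\rm in}$ on this region with $\varpi=\ep$. The sum solves (\ref{inn}) up to $O(t^{-\infty})$, with all derivatives.

We sum $\Sigma^\pm$ with $\varpi=d$. The cutoffs preserve the bounds (\ref{sz}), because $D'd/d=\cO(\eta^2/d^2)$. By (\ref{sz}), the sum solves (\ref{EK}) up to $\cO(\eta d^M)$ for every $M$.

By (\ref{match}) and Taylor's formula, the inner and outer sums differ by $O(t^{-\infty})$, with all derivatives, for $\ep^{-1/2}\le\pm z\le2\ep^{-1/2}$. For $\pm z\ge0$ we set
\[
\Sigma_j=\chi(\ep^{1/2}z)\Sigma^{\rm in}+\big(1-\chi(\ep^{1/2}z)\big)\Sigma^\pm .
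\]
This function is smooth. It satisfies (b), since all its terms other than $S_0$ carry a factor $\ep$, up to powers of $\tau$. We have $d\asymp\eta+|y-y_j|$. Hence the error of $\Sigma_j$ in (\ref{EK}), and each of its derivatives $D^i\partial_y^l$, is $O(\eta(\eta+|y-y_j|)^M)$ for every $M$.

\medskip
\noindent\textbf{Step 2: gluing.} For a small $\delta'>0$, put
\[
\Sigma^{(0)}=(\rho_*,0)+\sum_j\chi\Big(\frac{y-y_j}{\delta'}\Big)(\Sigma_j-\e_j).
\]
By (\ref{sz}), the outer sums $\Sigma^\pm=(\rho^\pm,U^\pm)$ satisfy
\[
|\rho^\pm-m_j|\le Cd^\nu,\qquad |D'\rho^\pm|+|\eta\,\partial_y\rho^\pm|+|U^\pm|+|\eta\,\partial_yU^\pm|\le C\eta^\nu .
\]
Thus $\rho^\pm$ converge at the rate $\eta^\nu$, uniformly in $y'$, to continuous functions equal to $m_j+O(|y'|^\nu)$. Replacing $y'$ by $y-y_j$ costs $O(\eta^\nu)$. Consequently $\Sigma^{(0)}$ satisfies (d). If $\delta'$ is small and $t$ is large, its density is positive and $\rho_\infty$ has the properties in Theorem \ref{T1}(a).

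\medskip
\noindent\textbf{Step 3: the remote region.} Let $d_0(y)=\min\{1,|y-y_1|,\dots,|y-y_N|\}$. For $q>0$, let $\mathcal S^q$ be the class of functions with
\[
|D^i\partial_y^lf|\le C_{ilM}\,\eta^qd_0^M\langle y\rangle^{-q-l}\qquad\text{for all }i,l,M .
\]
Such a function is negligible on every region $d_0\le C\eta$. We divide the first equation of (\ref{EK}) by $\rho$ and use $(\log\rho,U)$ as the unknown:
\begin{equation}\label{logEK}
(D+B)(\log\rho,U)+\eta\Big(U_y+U(\log\rho)_y,\ \big(\tfrac12U^2+\rho^\sigma-h^2Q\big)_y\Big)=0 .
\end{equation}
Split the error of $\Sigma^{(0)}$ in (\ref{logEK}) by means of the cutoffs $\chi((y-y_j)/\eta)$. By Step 1 and (\ref{sz}), it is the sum of a negligible function and an element of $\mathcal S^1$.

Fix $q_0\in(0,1)$ such that $2b/\sigma-q_0$ is not an integer. If $\sigma>1/2$, we also require $q_0\sigma>1-\sigma$. Suppose that, modulo negligible functions, the current error is $f\in\mathcal S^q$, with $q-q_0$ a nonnegative integer. We can solve $(D+B)g=-f$ with $g\in\mathcal S^q$. Indeed, we integrate from $t=\infty$, except for the second component when $q\sigma/2<b$, which we integrate from a fixed initial time.

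Add $g$ to $(\log\rho,U)$. The new error is the resulting change in the second term of (\ref{logEK}). Take $C$ large. For $d_0\le2C\eta$ this change is negligible, since the derivatives of the coefficients are bounded by powers of $t$. For $d_0\ge C\eta$ those derivatives are bounded by powers of $1/d_0$. Moreover $U$, $\rho^\sigma$ and $\langle y\rangle(\log\rho)_y$ are symbols of order zero at infinity. Hence, modulo negligible functions, the new error lies in $\mathcal S^{q+1}$.

We sum the successive corrections with $\varpi=\eta/\langle y\rangle$. This gives a pair $\Sigma=(\rho,U)$ whose error in (\ref{logEK}) is negligible. The total correction lies in $\mathcal S^{q_0}$, so (b) and (d) are preserved, and the bounds on $\rho$ and $U$ in (c) hold.

\medskip
\noindent\textbf{Step 4: the phase.} Choose $\theta$ with $h\theta_y=U$. Then $\mathcal B_y$ is negligible. Hence, modulo a negligible function,
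\[
\mathcal B=\beta_0(t)+\beta_1(t)H(y),
\]
where $H$ is a fixed smooth step function and $\beta_1=O(t^{-\infty})$ with all its derivatives. We remove $\beta_0$ by adding a function of $t$ to $\theta$. We remove $\beta_1H$ by adding $H(y)\int_t^\infty\ep^{-1}\beta_1\,ds/s$, which changes $U$ negligibly. This proves (a). The remaining bounds in (c) follow from (\ref{E}).

Finally, fix $y\notin\{y_j\}$. There $U,U_y=O(\eta^{q_0})$, and the spatial derivatives of $\rho$ are bounded. The first equation of (\ref{EK}) gives $\rho-\rho_\infty=O(\eta^{1+q_0})$. Then (\ref{E}) gives
\[
D\Big(\theta+\frac{t^{1-\sigma}}{1-\sigma}\rho_\infty^\sigma\Big)=O(\ep^{-1}\eta^{2q_0})=O(t^{1-\sigma-q_0\sigma}),
\]
and (e) follows from the choice of $q_0$. \qed

\section{The linearized equation}\label{S4}
Let $\Sigma$ be given by Proposition \ref{app}. The linearization of (\ref{EK}) at $\Sigma$ is
\[
\Lambda r=(D+B)r+\eta\,\partial_y\big(\cF_h'(\Sigma)r\big).
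\]
In this section $\langle f,g\rangle=h^{-1}\int f\cdot g\,dy$. Lebesgue and Sobolev norms near a soliton refer to the variable $z=z_j$. For $r=(a,w)$ we put $\varphi=a/\rho$ and
\[
\|r\|_*^2=h^{-1}\int\rho\,\big(w^2+\rho^\sigma\varphi^2+h^2\varphi_y^2\big)\,dy .
\]
On $|\zeta_j|\le2$ this is equivalent to the norm of $H^1\times L^2$. We say that $r$ is \emph{regular} if $\sqrt\rho\,(\varphi,w)$ belongs to $C_t(H^4\times H^3)\cap C_t^1(H^2\times H^1)$. Regularity justifies the integrations by parts below.

\begin{prop}\label{linest}
There are $C_0$ and $t_1$ such that every regular $r$ on $[t,T]\subset[t_1,\infty)$ with $r(T)=0$ satisfies
\[
\|r(t)\|_*\le\int_t^Ts^{C_0}\|\Lambda r(s)\|_*\,ds .
\]
\end{prop}

\subsection{An energy in a moving frame}
We use a frame that follows each soliton nearby, and follows the fluid elsewhere. Set
\[
\widetilde U=U+\sum_j\chi(\zeta_j)(\gamma_j-U),\qquad \cD=D+\eta\widetilde U\partial_y,\qquad \cH=J\big(\cF_h'(\Sigma)-\widetilde U\big).
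\]
Then
\begin{equation}\label{Dr}
\cD r=-(B+\eta\widetilde U_y)r-\eta J(\cH r)_y+\Lambda r .
\end{equation}
By (\ref{lin}), the quadratic form of $\cH$ is
\begin{equation}\label{Q}
\cQ(r)=h^{-1}\int\rho\Big(w^2+2(U-\widetilde U)\varphi w+\sigma\rho^\sigma\varphi^2+\frac{h^2}4\varphi_y^2\Big)dy .
\end{equation}
In particular $|\langle\cH r,f\rangle|\le C\|r\|_*\|f\|_*$.

\begin{lem}\label{en}
For regular $r$ we have
\begin{equation}\label{dQ}
|D\cQ(r)-2\langle\cH r,\Lambda r\rangle|\le C\|r\|_*^2 .
\end{equation}
If $\Gamma$ is smooth and supported in $|\zeta_j|\le2$, then
\begin{equation}\label{test}
\big|D\langle J\Gamma,r\rangle-\langle J\Gamma,\Lambda r\rangle-\ep^{-1}\langle\cH\partial_z\Gamma,r\rangle\big|\le C\big(\|\Gamma\|_{L^2}+\|\cD\Gamma\|_{L^2}\big)\|r\|_* .
\end{equation}
\end{lem}
\begin{proof}
On $|\zeta_j|\le2$ we have
\[
\cD=\partial_\tau+bz\partial_z+\ep^{-1}(\widetilde U-\gamma_j)\partial_z,
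\]
and the last term is supported where $|z|\asymp\ep^{-1}$. Let $\mu=\eta\widetilde U_y+\cD\log\rho$. Outside the regions $|\zeta_j|\le2$, this is the error in the first equation of (\ref{logEK}), so it is negligible there. Proposition \ref{app}(b),(c) therefore gives, on the whole line,
\begin{equation}\label{coef}
|\eta\widetilde U_y|+|\cD\log\rho|+|\cD(U-\widetilde U)|\le C,\qquad |h\mu_y|\le C\rho^{\sigma/2}.
\end{equation}

We differentiate (\ref{Q}) using $D\int f\,dy=\int(\cD f+\eta\widetilde U_yf)\,dy$. By (\ref{coef}), the terms in which no time derivative falls on $(\varphi,w)$ are $O(\|r\|_*^2)$. In the others we insert (\ref{Dr}). Its last term contributes $2\langle\cH r,\Lambda r\rangle$. Its middle term contributes nothing, since $\cH r\cdot J(\cH r)_y$ is an exact derivative. The remaining contributions to $\cD\varphi$, $\cD\varphi_y$ and $\cD w$ are, respectively,
\[
-\mu\varphi,\qquad -(\mu+\eta\widetilde U_y)\varphi_y-\mu_y\varphi,\qquad -(b+\eta\widetilde U_y)w .
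\]
By (\ref{coef}) they give $O(\|r\|_*^2)$. This proves (\ref{dQ}). The estimate (\ref{test}) follows in the same way from (\ref{Dr}), the symmetry of $\cH$, and the identity $\eta\partial_y=\ep^{-1}\partial_z$.
\end{proof}

\subsection{Proof of Proposition \ref{linest}}
Each soliton gives $\cQ$ one negative direction and one almost null direction. We control them by means of
\[
\Gamma_j=\chi(\zeta_j)(\Sigma-\e_j),\qquad Z_j=\partial_z\Gamma_j .
\]
Note that $\langle J\Gamma_j,Z_j\rangle=0$. The support of $\Gamma_j$ has length $O(\ep^{-1})$ in $z$. Hence Proposition \ref{app}(b) gives
\begin{equation}\label{G}
\|\Gamma_j-(S_0^j-\e_j)\|_{H^2}\to0,\qquad \|\cD\Gamma_j\|_{L^2}\le C .
\end{equation}
We also have
\begin{equation}\label{Z}
\|\cH Z_j\|_{L^2}\le C\ep,\qquad \|\Lambda Z_j+bZ_j\|_*\le C\ep .
\end{equation}
Indeed, on $|\zeta_j|\le1$ we have $Z_j=h\Sigma_y$. There, up to negligible terms, (\ref{inn}) says that $J\cH Z_j=-\ep(\cD+B)\Gamma_j$, and the $y$-derivative of (\ref{EK}) says that $\Lambda Z_j=-bZ_j$. On $1\le|\zeta_j|\le2$, each derivative in $z$ gains a factor $\ep$. So $\cH Z_j$, $Z_j$, $\Lambda Z_j$ and their $z$-derivatives are $O(\ep^{7/4})$ there. This region contributes $O(\ep^{5/4})$ to (\ref{Z}).

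Choose $\psi_j=\psi_j(z_j)$ as in Lemma \ref{spec}(b). By (\ref{G}), $\langle\psi_j,Z_j\rangle\to1$. For large $t$ the supports belonging to different solitons are disjoint. We may thus write
\[
r=r'+\sum_j\beta_j(t)Z_j,\qquad \langle\psi_j,r'\rangle=0 .
\]
Put $\Pi_j=\langle J\Gamma_j,r'\rangle$ and
\[
\mathcal M=\cQ(r')+C_1\sum_j\Pi_j^2+\ep^2|\beta|^2 .
\]

We claim that, for $C_1$ and $t$ large,
\begin{equation}\label{coer}
\mathcal M\asymp\|r'\|_*^2+\ep^2|\beta|^2 .
\end{equation}
Take a smooth partition $\sum_{j=0}^N\pi_j^2=1$. For $j\ge1$, let $\pi_j$ be a fixed function of $\zeta_j$, equal to $1$ for $|\zeta_j|\le1/2$ and supported in $|\zeta_j|\le1$. Then
\[
\cQ(r')=\sum_{j=0}^N\cQ(\pi_jr')+O(\ep^2\|r'\|_*^2),
\]
and the same formula holds for $\|r'\|_*^2$. At the points of the support of $\pi_0$ where $U\ne\widetilde U$, we have $\rho=m_j+o(1)$ and $|U-\widetilde U|\le|c_j|+o(1)$ for some $j$. Since $c_j^2<\sigma m_j^\sigma$, the integrand in (\ref{Q}) is positive definite on that support. Thus $\cQ(\pi_0r')\gtrsim\|\pi_0r'\|_*^2$. For $j\ge1$, the coefficients of $\cQ$ converge uniformly on the support of $\pi_j$ to those of the form of $\cH_0$. Also, by (\ref{G}),
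\[
\langle J(S_0^j-\e_j),\pi_jr'\rangle=\Pi_j+o(\|r'\|_*).
\]
Lemma \ref{spec}(b) now gives (\ref{coer}).

To differentiate $\mathcal M$, we use (\ref{Z}) to write
\[
\Lambda r'=f-\sum_j(D\beta_j-b\beta_j)Z_j,\qquad \|f\|_*\le\|\Lambda r\|_*+C\ep|\beta| .
\]
Apply (\ref{test}) to $r'$ with $\Gamma=J\psi_j$. Since $\langle\psi_j,r'\rangle=0$ for all times, we get
\[
\ep|D\beta_j-b\beta_j|\le C\big(\|r'\|_*+\|f\|_*\big).
\]
Next take $\Gamma=\Gamma_j$. Using $\langle J\Gamma_j,Z_j\rangle=0$, (\ref{G}) and (\ref{Z}), we get
\[
|D\Pi_j|\le C\big(\|r'\|_*+\|f\|_*\big).
\]
Finally, $|\langle\cH r',Z_j\rangle|\le C\ep\|r'\|_*$ by (\ref{Z}). So (\ref{dQ}) gives
\[
|D\cQ(r')|\le C\|r'\|_*\big(\|r'\|_*+\|f\|_*\big).
\]
Together with (\ref{coer}), these three estimates yield
\[
|D\mathcal M|\le C\mathcal M+C\mathcal M^{1/2}\|\Lambda r\|_* .
\]
Since $D=t\partial_t$, Gronwall's inequality loses only a power of the time. As $\mathcal M(T)=0$ and $\|r\|_*\le C\ep^{-1}\mathcal M^{1/2}$, the proposition follows. \qed

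\section{The proofs of Theorems \ref{T1} and \ref{T2}}\label{S5}
\subsection{Estimates for the remainder}
Let $s=2n+2$. We look for a solution of (\ref{veq}) of the form $v=V+\omega$, and we write $\omega=Vg$. The equation for $\omega$ is
\begin{equation}\label{om}
i\ep D\omega+\tfrac12h^2\omega_{yy}=(1+\sigma)\rho^\sigma\omega+q\,\overline\omega+G,\qquad q=\sigma\rho^\sigma e^{2i\theta},
\end{equation}
where
\[
G=\rho^\sigma V\mathcal N(g)-EV,\qquad \mathcal N(g)=|1+g|^\alpha(1+g)-1-(1+\sigma)g-\sigma\overline g .
\]
The function $\mathcal N$ is smooth for $|g|<1$ and vanishes to second order at $0$.

By Proposition \ref{app}(c), the derivatives of $V^{\pm1}$ of order at most $s$ are bounded by $t^C\langle y\rangle^{\mp n}$. With the Sobolev embedding and the choice of $s$, this gives
\begin{equation}\label{g}
\|g\|_{W^{s/2,\infty}}+\sum_{i+l\le s}\|\langle y\rangle^{i-n}\partial_y^lg\|_{L^2}\le t^C\|\omega\|_s .
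\end{equation}
Suppose that the right side is at most $1/2$. For $l\le s$, each term of $\partial_y^l\mathcal N(g)$ is bounded by a product of at least two factors $|\partial_y^ig|$, $0\le i\le l$. At most one of them has order greater than $s/2$. Hence, for every $M$,
\begin{equation}\label{Gest}
\|G\|_s\le t^C\|\omega\|_s^2+C_Mt^{-M}.
\end{equation}
For the same reason $G$ is locally Lipschitz in $\omega\in X^s$ on this set. So (\ref{om}) is locally well posed there.

\begin{prop}\label{exact}
For every sufficiently large $K$, there are $t_0$ and a solution $\omega\in C([t_0,\infty);X^{s-1})$ of (\ref{om}) with $\|\omega(t)\|_s\le t^{-K}$.
\end{prop}
\begin{proof}
We solve (\ref{om}) backward from $\omega(T)=0$. Assume that $\|\omega(t)\|_s\le t^{-K}$ on an interval $[t_*,T]\subset[t_0,\infty)$. We will improve this bound by a factor $1/2$. The constants $C$ below are independent of $K$ and $T$, and $t_0$ is large depending on $K$. By (\ref{Gest}), $\|G\|_s\le t^{C-2K}$.

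\smallskip
\noindent\textbf{Estimate of $\|\omega\|_{L^2}$.} Dividing (\ref{om}) by $V$ gives
\[
i\ep(D+\eta U\partial_y)g+\frac{h^2}{2\rho}(\rho g_y)_y-2\sigma\rho^\sigma\re g=F,\qquad F=\frac GV-Eg .
\]
The pair $r=(2\rho\re g,\ h\im g_y)$ is regular. Taking the imaginary part of this equation and the derivative of its real part, we find
\[
\Lambda r=\Big(\frac{2\rho}\ep\big(\im F+2\re g\,\im E\big),\ -\eta\re F_y\Big).
\]
Thus $\|\Lambda r\|_*\le t^{C-2K}$. For large $K$, Proposition \ref{linest} gives $\|r\|_*\le t^{C-2K}$. Next, $q\overline\omega^2=\sigma\rho^{1+\sigma}\overline g^2$, so (\ref{om}) gives
\[
\ep\big|D\|\omega\|_{L^2}^2\big|\le C\int\rho^{1+\sigma}|\re g||g|\,dy+2\|G\|_{L^2}\|\omega\|_{L^2}\le C\big(\|r\|_*+\|G\|_{L^2}\big)\|\omega\|_{L^2}.
\]
Hence $\|\omega\|_{L^2}\le t^{C-2K}$. By interpolation with the assumed bound,
\begin{equation}\label{low}
\|\omega\|_{s-1}\le t^{C-K-K/s}.
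\end{equation}

\smallskip
\noindent\textbf{Estimate of $\|\omega\|_s$.} Let $f=\partial_y^{s-1}\omega$. Write $\simeq$ for equality up to terms bounded by $t^C\|\omega\|_s(\|\omega\|_{s-1}+\|G\|_s)$. The following identities are justified by the usual regularization. The coefficient of $\omega$ in (\ref{om}) is real, so
\[
\ep D\|f_y\|_{L^2}^2\simeq2\im\int q\,\overline f_y^{\,2}\,dy,\qquad \ep D\re\int q\,\overline f^{\,2}\,dy\simeq-h^2\im\int q\,\overline f_y^{\,2}\,dy .
\]
Also $h^2/\ep=1/t$, and $|q|\le C\langle y\rangle^{-1}$ because $n\alpha\ge1$. Therefore
\[
D\|\langle y\rangle^s\omega\|_{L^2}^2\simeq O(t^{-1}\|\omega\|_s^2).
\]
Now set
\[
\mathcal E=\|f_y\|_{L^2}^2+\|\langle y\rangle^s\omega\|_{L^2}^2+2h^{-2}\re\int q\,\overline f^{\,2}\,dy .
\]
The terms of top order cancel in $D\mathcal E$, and (\ref{low}) gives
\[
|D\mathcal E|\le Ct^{-2K-1}+t^{C-2K-K/s}.
\]
We integrate from $T$, and use (\ref{low}) once more for the last term of $\mathcal E$. For $K$ and then $t_0$ large, we obtain
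\[
\|\omega(t)\|_s^2\le Ct^{-2K-1}+t^{C-2K-K/s}\le\tfrac14t^{-2K}.
\]

By continuity, the solution exists on $[t_0,T]$ and satisfies $\|\omega(t)\|_s\le t^{-K}$ there, with $t_0$ independent of $T$. On compact time intervals, $\partial_t\omega$ is bounded in $X^{s-2}$, uniformly in $T$. The embedding $X^s\subset X^{s-1}$ is compact. Along a sequence $T\to\infty$ the solutions therefore converge in $C_{\rm loc}([t_0,\infty);X^{s-1})$. The limit has the required properties.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Let $v=V+\omega$, with $\omega$ given by Proposition \ref{exact}. By (\ref{g}), $|\omega|\le|V|/2$, so $v$ has no zeros. By Proposition \ref{app}(c), $v\in C([t_0,\infty);X^{n-1})$. Dilations and multiplication by $e^{ix^2/2t}$ preserve $X^{n-1}$. Hence $u=t^{-1/2}e^{ix^2/2t}v(t,x/t)$ is a solution of (\ref{NLS}) in the same class. With $y=x/t$, define
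\[
\Theta(t,x)=\theta(t,y)-\sum_j\int_{-\infty}^{z_j}Y_j,\qquad x_j(t)=t\,\xi_j(t).
\]
Since $th=t^{\alpha/4}$, we have
\[
z_j=t^{-\alpha/4}(x-x_j(t)),\qquad \partial_x\Theta=t^{-\alpha/4}\Big(U-\sum_jY_j(z_j)\Big).
\]
After decreasing $\kappa$, formula (\ref{main}) and parts (a) and (b) follow from Proposition \ref{app}(d) and (\ref{xi}). Part (c) follows from Proposition \ref{app}(d),(e) and dominated convergence, since $|V|\le C\langle y\rangle^{-n}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Apply Theorem \ref{T1} with $N=1$, with $n\ge k+1$, and with an admissible speed provided by Lemma \ref{adm}. Translate the resulting solution by $t_0$ in time, and call it $u$ again. Write $\widetilde x(t)=x_1(t+t_0)$. Since $\rho_\infty$ is continuous and vanishes at infinity, (\ref{main}) gives, uniformly in $y$,
\begin{equation}\label{mod}
\sqrt t\,|u(t,ty)|=\sqrt{\rho_\infty(y)}\,\Big|\phi_{m_1,c_1}\Big(\frac{ty-\widetilde x(t)}{(t+t_0)^{\alpha/4}}\Big)\Big|+o(1).
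\end{equation}
In particular $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$.

For $y\ne y_1$, the right side of (\ref{mod}) tends to $\sqrt{\rho_\infty(y)}$. This continuous function is therefore the only possible limit in $L^\infty$. But at the points $y=\widetilde x(t)/t$, which tend to $y_1$, the right side tends to
\[
\sqrt{R_1(0)}<\sqrt{m_1}=\sqrt{\rho_\infty(y_1)} .
\]
This proves (a).

By (\ref{mod}), $|u(t)|$ varies by at least a fixed multiple of $t^{-1/2}$ on an interval of length $O(t^{\alpha/4})$. The Cauchy--Schwarz inequality gives
\[
\|\mathcal Lu\|_{L^2}=t\,\|\partial_x(e^{-ix^2/2t}u)\|_{L^2}\ge t\,\big\|\partial_x|u|\big\|_{L^2}\gtrsim t^{1/2-\alpha/8},
\]
which is (b).

Finally, the scaling $u\mapsto\mu^{2/\alpha}u(\mu^2t,\mu x)$ preserves the equation and all these properties. For $\mu\le1$, the rescaled initial value has $X^k$ norm at most $C\mu^{2/\alpha-1/2-k}$. If $\alpha<4/(2k+1)$, this tends to zero with $\mu$.
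\end{proof}

\end{document}
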